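\documentclass[a4paper,11pt,leqno]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Prop}[The]{Proposition}
\newtheorem{Cor}[The]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\sB}{\mathsf B}
\newcommand{\sF}{\mathsf F}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\title{\normalsize\textbf{TRANSIENCE IMPLIES BALLISTICITY FOR RANDOM WALKS\\ ON REVERSIBLE LATTICE GASES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a uniformly elliptic random walk on $\Z$ with bounded steps, whose jump law is an arbitrary local function of a lattice gas in equilibrium. The gas can be any finite-range dynamics that is reversible for a product measure and lets neighbouring sites exchange their states. We prove that the walk has a deterministic speed, that this speed is continuous in all parameters, and that the walk is recurrent whenever the speed vanishes. Transience at zero speed, which is common in static environments, therefore never occurs. Neither the gas nor the walk is assumed to be monotone, and no parameter is assumed to be small or large. A special case settles the behaviour of the random walk on the exclusion process at its critical density. The proof uses entropy estimates in place of couplings and sprinkling. One of them is a diffusive light cone for general reversible gases: up to time $T$, the full histories of two half-lines at distance $D$ are independent up to an error $Ce^{-cD/\sqrt T}$.
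\end{abstract}

\section{Introduction}

A basic question about a walk in a random medium is whether it can escape to infinity in a given direction without having a positive speed. For i.i.d.\ static media it can in dimension one \cite{Sol,KKS}. For uniformly elliptic ones in higher dimensions, a recent preprint \cite{OAI} states that it cannot. If a one-dimensional medium evolves in time, its traps eventually dissolve, and one may hope that transience again forces ballisticity. This is far from clear when the dynamics conserves mass, since the medium then relaxes slowly and carries its density fluctuations along with the walk. Simulations have in fact suggested the opposite \cite{AT}.

Conchon-Kerjan, Kious and Rodriguez \cite{CKR} studied the nearest-neighbour walk that is pushed to the right by the particles of a symmetric exclusion process. Building on \cite{HKT}, they proved that it is ballistic at all densities but one, $\rho_c$. Outside a symmetric case, the behaviour at $\rho_c$ remained open. Their method rests on three kinds of order. The dynamics preserves the order of configurations, the drift is increasing in the configuration, and two walks cannot cross without meeting.

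We show that transience implies ballisticity at every value of the parameters, and that none of these three properties is needed.

\subsection{Main results}\label{ss:results}

Let $\cA$ be a finite set, $\pi$ a probability on $\cA$ with full support, and $\mu=\pi^{\otimes\Z}$. Fix $r\ge1$ and rates $q(\xi,\xi')\ge0$ indexed by words $\xi,\xi'\in\cA^{[0,r]}$. For each $x\in\Z$, the word $\xi$ seen on $[x,x+r]$ is replaced by $\xi'$ at rate $q(\xi,\xi')$. We call the resulting process $(\eta_t)$, started from $\mu$, a \emph{reversible lattice gas} if
\begin{itemize}
\item $q$ satisfies detailed balance with respect to $\pi^{\otimes(r+1)}$, and
\item for some fixed $0\le i<r$, exchanging the letters $i$ and $i+1$ has positive rate in every word where they differ.
\end{itemize}
Examples are the symmetric simple exclusion process (SEP), its finite-range and multi-species versions, and speed-change exclusion processes that are reversible for Bernoulli measures. The latter are in general neither attractive nor of gradient type. Reversible reactions may be added to any of these.

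Given $\eta$, the walk starts at $X_0=0$ and jumps at time $n$ from $x$ to $x+y$ with probability
\begin{equation}\label{eq:rule}
p\big(\eta_n|_{[x-r,x+r]},\,y\big),\qquad y\in\mathcal S .
\end{equation}
Here $\mathcal S=\{-R,\dots,R\}$ for some $R\ge1$, or $\mathcal S=\{-1,1\}$. The only assumption on the rule is that $p(\xi,y)>0$ for all words $\xi$ and all $y\in\mathcal S$. We write $\P$ for the joint law of $(\eta,X)$.

\begin{The}\label{T:main}
For every reversible lattice gas and every rule \eqref{eq:rule}, there is a deterministic $v$ such that $X_n/n\to v$ almost surely. Moreover:
\begin{itemize}
\item[(i)] if $v=0$, then almost surely $X$ visits every site infinitely often;
\item[(ii)] $\P(|X_n-vn|>\eps n)=O(n^{-M})$ for all $\eps,M>0$;
\item[(iii)] for fixed $\cA,r,\mathcal S$, the speed $v$ is a continuous function of $(\pi,q,p)$.
\end{itemize}
In particular, if $\P(X_n\to+\infty)>0$ then $v>0$.
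\end{The}

Thus transience is an open condition, and a continuous path of models that goes from right-transience to left-transience contains a recurrent model.

The model of \cite{CKR} is the SEP at density $\rho$, with a walk that steps right with probability $p_\bullet$ from an occupied site and $p_\circ<p_\bullet$ from an empty one. Let $\theta(\rho)$ be the probability that this walk goes arbitrarily far to the right without visiting $-1$. By \cite[Theorem 1.2]{CKR}, its speed is negative for $\rho<\rho_c$ and positive for $\rho>\rho_c$. Theorem~\ref{T:main} then gives the following, which answers the questions on the critical density raised in \cite[\S1.2.2, item 1]{CKR}.

\begin{Cor}
In this model the law of large numbers holds at all $\rho\in(0,1)$, with a continuous speed. If $\rho_c\in(0,1)$, then $v(\rho_c)=0$, the walk is recurrent at $\rho_c$, and $\theta(\rho_c)=0$.
\end{Cor}

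One ingredient of the proof concerns the gas alone.

\begin{The}[Diffusive light cone]\label{T:cone}
For every reversible lattice gas there are $c,C>0$ such that, for all $D,T\ge1$, the joint law of
\[
(\eta_t(x):x\le0,\ 0\le t\le T)\quad\text{and}\quad(\eta_t(x):x\ge D,\ 0\le t\le T)
\]
is within total variation distance $Ce^{-cD/\sqrt T}$ of the product of its marginals.
\end{The}

The bound has no prefactor depending on $T$, and this is essential for us. If $D$ is a large constant times $\sqrt T$, the number of SEP particles that visit both half-lines is of order $\sqrt T$. The theorem says that they carry almost no information.

\subsection{Discussion}

\paragraph{Related works.}
Laws of large numbers for environments with fast polynomial mixing were proved by Blondel, Hil\'ario and Teixeira \cite{BHT} for nearest-neighbour walks, and by Allasia \cite{Al} for bounded steps. Their conditions exclude conservative systems such as the SEP. For the SEP, Huveneers and Simenhaus \cite{HS} treated fast and slow environments, and Hil\'ario, Kious and Teixeira \cite{HKT} treated all but two densities. The two exceptions were shown to coincide in \cite{CKR}. Conchon-Kerjan and Palaniappan \cite{CP} extended the law of large numbers to a class of monotone environments, outside a countable set of densities. They record existence and continuity of the speed at the critical point as open. The results of \cite{HKT,CKR,CP} all use sprinkling, that is, a monotone comparison between slightly different densities. Without it, \cite{ABHS} proves a law of large numbers for walks that are assumed to outrun the environment.

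Several ideas below have older sources. Exchanging the tails of two paths goes back to Karlin and McGregor \cite{KM}, and Allasia \cite{Al} used ellipticity to make up for the lack of order between walks. Our treatment of the maximal speed is inspired by \cite{BHT,HKT}. Spatially weighted entropy estimates originate with Fritz \cite{Fr}; see also the cutoff estimate in \cite{JLQY}. The averaging step in Lemma~\ref{L:hardy} is in the spirit of Lu and Yau \cite{LY}. Here these tools are applied to the law of the gas conditioned on a recorded history.

\paragraph{Open questions.}
We do not determine the order of the fluctuations at zero speed, which is the other main problem posed in \cite{CKR}. Nor do we prove a central limit theorem for general gases when $v\ne0$. For a general monotone family of rules, we do not know whether $v$ can vanish on an interval. Finally, Section~\ref{s:gas} uses that $\mu$ is a product measure and that the gas is reversible, so Kawasaki dynamics at finite temperature and asymmetric exclusion are not covered.

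\subsection{Overview of the proof}

Transience is a qualitative hypothesis. It makes certain probabilities tend to zero, at no known rate. We first turn it into a finite-size criterion in a box of width of order $w$ and duration $w^2$.

\emph{First part: backtracks are subdiffusive.} Consider a path that crosses a wide strip to the left. A transient walk started at a fixed space-time point is unlikely to do this, so the crossing is unlikely to be under way at any one of $K$ prescribed times. It must then take place between two consecutive such times. By Theorem~\ref{T:cone}, these fast crossings have an exponential tail in their width. Hence multiplying the duration by $K$ multiplies the size of the largest backtrack by much less than $\sqrt K$, as long as that size is at least diffusive.

\emph{Second part: progress is at least diffusive.} A rare local configuration cannot survive for many diffusive times, even by moving (condition (C.2) below). So as long as the progress of the walk is less than diffusive, it grows almost linearly in time. Together with the first part, this gives the criterion at some scale. The criterion then propagates to larger scales, with errors that decay faster than any power.

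\emph{Third part: the speed.} We compare the fastest and the slowest way to cross a block. Their mean durations are almost superadditive and almost subadditive, respectively. If the fastest speed is positive, a path that attains it pushes the actual walk ahead of it. This forces transience, and the two speeds agree.

Since paths may cross, ``pushes'' has to be understood in a weak sense. A switching argument shows that starting further to the right increases the probability of a leftward event by at most a constant factor. This suffices because we only apply it to events of small probability.

\subsection{Organization of the paper}
Section~\ref{s:setup} contains the setup and the switching lemma. In Section~\ref{s:main} we state a general theorem under two decoupling conditions and reduce it to three propositions. These are proved in Sections~\ref{s:crit} and~\ref{s:speed}. Section~\ref{s:gas}, which can be read independently, verifies the conditions for lattice gases.

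\section{Setup and useful facts}\label{s:setup}

\subsection{Notation}
Intervals of sites, and of times for the walk, are sets of integers. Non-integer lengths are rounded down. An event depending on a large parameter $L$ holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(L^{-M})$ for every $M$. The constants $c,C$ may change from line to line.

\subsection{Environment and random walk}
Until Section~\ref{s:gas}, an \emph{environment} is a random field $\omega=(\omega_{x,t})_{(x,t)\in\Z^2}$ of probability vectors on $[-R,R]$, all of whose entries are at least $\kappa>0$. Its law is assumed to be invariant under translations of $\Z^2$. We write $\omega^{x,t}$ for the field seen from $(x,t)$. Under the quenched law $P_{x,s}=P^\omega_{x,s}$, the walk starts from $X_s=x$, and its step at time $t$ has law $\omega_{X_t,t}$. The annealed law of the walk from $(0,0)$ is $\P$, and $H_L=\inf\{t:X_t\ge L\}$.

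\begin{Lem}[Switching]\label{L:switch}
Let $\cW^-,\cW^+\subset\Z^2$ be disjoint sets such that $(x,t)\in\cW^\pm$ implies $(x\pm1,t)\in\cW^\pm$. Let $E$ be the event that $(X_t,t)$ visits $\cW^-$, and does so before visiting $\cW^+$. For all $\omega$, $s$ and $a\le b$,
\[
P_{b,s}(E)\le\kappa^{-2}P_{a,s}(E),\qquad P_{a,s}(X_t\to+\infty)\le\kappa^{-2}P_{b,s}(X_t\to+\infty).
\]
\end{Lem}

\begin{proof}
Let $Y,Y'$ be independent walks from $(a,s)$ and $(b,s)$. Call the step from $t$ to $t+1$ \emph{switchable} if $|Y'_{t+1}-Y_t|\le R$ and $|Y_{t+1}-Y'_t|\le R$. This holds in particular if $Y_t\le Y'_t$ and $Y_{t+1}>Y'_{t+1}$. Exchange the two paths from the end of the first switchable step onwards. This map is an involution, and it changes probabilities by a factor of at most $\kappa^{-2}$.

Suppose that $Y\notin E$ and $Y'\in E$. At the first time $\sigma$ when one of the walks is in $\cW^-\cup\cW^+$, we must have $Y_\sigma>Y'_\sigma$. So a switchable step is completed by time $\sigma$. After the exchange, the path from $a$ is in $E$ and the path from $b$ is not. With $u(x)=P_{x,s}(E)$, this gives
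\[
(1-u(a))\,u(b)\le\kappa^{-2}u(a)\,(1-u(b)).
\]
Adding $u(a)u(b)$ to both sides proves the first claim. The second is proved in the same way, since $Y_t>Y_t'$ for some $t$ if $Y$ tends to $+\infty$ and $Y'$ does not.
\end{proof}

The following extends to bounded steps a zero-one law of \cite{OS}.

\begin{Lem}\label{L:01}
Suppose that $\omega$ is ergodic under spatial shifts. Then either $X_n\to+\infty$ a.s., or $X_n\to-\infty$ a.s., or $X$ a.s.\ visits every site infinitely often.
\end{Lem}

\begin{proof}
Let $u(x,t)=P_{x,t}(X_n\to+\infty)$, and suppose that $\P(u(0,0)>\delta)>0$ for some $\delta>0$. Almost surely, for each $t$ there are arbitrarily negative $x$ with $u(x,t)>\delta$. By Lemma~\ref{L:switch}, $u\ge\kappa^2\delta$ everywhere. L\'evy's zero-one law, applied to the martingale $u(X_t,t)$, gives $X_n\to+\infty$ a.s. The same holds for $-\infty$. If both limits have probability zero, then $\liminf|X_n|<\infty$ a.s., because the steps are bounded. Ellipticity then gives the last alternative.
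\end{proof}

\subsection{Admissible processes}
To obtain local quantities, we let the walk behave in the worst possible way outside a given interval. Fix $\omega$ and an interval $I$. An adapted process $Y$ is \emph{$I$-admissible} if $|Y_{t+1}-Y_t|\le R$ for all $t$ and if, whenever $Y_t\in I$, the conditional law of the next step is $\omega_{Y_t,t}$. Such a process is admissible for every subinterval of $I$. The walk is admissible for every interval. For $a<b$ and $1\le\ell\le w$, set
\begin{align*}
\sB(a,b;s,T)&=\sup\Big\{P\big(\min_{s\le t\le s+T}Y_t\le a\big):\ Y\text{ is $(a,b)$-admissible},\ Y_s\ge b\Big\},\\
\sF(\ell,w)&=\sup\Big\{P\big(\min_{0\le t\le w^2}Y_t\le-2w\text{ or }Y_{w^2}<\ell\big):\ Y\text{ is $(-2w,2w)$-admissible},\ Y_0\ge0\Big\}.
\end{align*}
These suprema are computed by backward induction. They are continuous functions of $\omega$ restricted to $(a,b)\times[s,s+T)$ and to $(-2w,2w)\times[0,w^2)$, respectively. An admissible process may wait outside its interval. Hence $\sB(a,b;s,T)$ also bounds the conditional probability of reaching $(-\infty,a]$ by time $s+T$, from any stopping time in $[s,s+T]$ at which $Y\ge b$. Put
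\begin{gather*}
\alpha(w)=\P\big(X\text{ leaves $(-w,w)$ on the left}\big),\qquad \beta(w,T)=\E\,\sB(0,w;0,T),\\
\phi(\ell,w)=\E\,\sF(\ell,w),\qquad\phi(w)=\phi(w,w).
\end{gather*}
The function $\beta$ is non-increasing in $w$ and non-decreasing in $T$. We have
\begin{equation}\label{eq:sandwich}
\beta(4w,w^2)\le\phi(\ell,w)\le\kappa^{-2}\big(\alpha(2w)+\P(X_{w^2}<\ell)\big)+\beta(w,w^2).
\end{equation}
The first inequality follows from the definitions. For the second, suppose that the event in $\sF$ occurs. One possibility is that $Y$ visits $[2w,\infty)$ and later $(-\infty,w]$, which has probability at most $\sB(w,2w;0,w^2)$. Otherwise $Y$, which moves as the quenched walk inside $(-2w,2w)$, leaves this interval on the left or stays in it and ends below $\ell$. Lemma~\ref{L:switch} moves its starting point to $0$.

\section{Main results}\label{s:main}

\subsection{Conditions on the environment}
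\begin{itemize}
\item[(C.1)] \emph{(Lateral decoupling).} There is $c_1>0$ such that, for all $D,T\ge1$, the joint law of $(\omega_{x,t})_{x\le0,\,0\le t\le T}$ and $(\omega_{x,t})_{x\ge D,\,0\le t\le T}$ is within total variation distance $c_1^{-1}e^{-c_1D/\sqrt T}$ of the product of its marginals.
\item[(C.2)] \emph{(Rare events do not persist).} For every $M$ there is $n_0(M)$ such that the following holds for all $n\ge n_0(M)$ and $w\ge1$. Let $B_{i,j}$, for $1\le i\le3n$ and $0\le j<n$, be events of probability at most $n^{-8}$. Suppose that $B_{i,j}$ is determined by $\omega$ on $I_{i,j}\times[jw^2,(j+1)w^2)$, where $I_{i,j}$ is an interval of at most $4w$ sites. Then
\[
\P\big(\#\{j:B_{i,j}\text{ occurs for some }i\}>n^{1/4}\big)\le n^{-M}.
\]
\end{itemize}
We call $R$, $\kappa$, $c_1$ and $n_0(\cdot)$ the \emph{data}. Until Section~\ref{s:gas}, constants depend only on the data unless stated otherwise. Both conditions are invariant under spatial reflection, and (C.1) implies ergodicity under spatial shifts. Condition (C.2) cannot be dropped: an i.i.d.\ static environment satisfies (C.1), and its walk can be transient at zero speed.

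\subsection{Main result}

\begin{The}\label{T:gen}
Assume (C.1) and (C.2). There is $v\in[-R,R]$ such that, for every $\eps>0$, $|X_n-vn|\le\eps n$ w.o.p. If $v=0$, then $X$ a.s.\ visits every site infinitely often. Among environments with the same data, $v$ is continuous with respect to convergence of finite-dimensional distributions.
\end{The}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If $\mathcal S=\{-R,\dots,R\}$, let $\omega_{x,t}$ be the vector \eqref{eq:rule} at $(x,t)$. If $\mathcal S=\{-1,1\}$, consider $X_{2n}/2$ instead. It is a uniformly elliptic walk with $R=1$, whose jump law at $(x,t)$ is a function of $\eta_{2t}$ and $\eta_{2t+1}$ near the site $2x$. In both cases (C.1) follows from Theorem~\ref{T:cone} and (C.2) from Proposition~\ref{P:C2}, with data that are locally uniform in $(\pi,q,p)$. The finite-dimensional distributions of $\omega$ depend continuously on these parameters. So Theorem~\ref{T:gen} applies, and almost sure convergence follows from the Borel--Cantelli lemma.
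\end{proof}

\subsection{Key propositions and proof of Theorem~\ref{T:gen}}
Conditions (C.1) and (C.2) are in force until the end of Section~\ref{s:speed}. Our finite-size criterion is
\begin{equation}\label{eq:crit}
\phi(w)<K_1^{-20}\quad\text{for some }w\ge1,
\end{equation}
where $K_1$ is the constant in the next statement.

\begin{Prop}\label{P:apriori}
There is $K_1\ge2$ such that \eqref{eq:crit} implies the following. For every $\eps>0$, w.o.p.\ as $T\to\infty$,
\begin{equation}\label{eq:apriori}
X_t-X_s\ge T^{-\eps}(t-s)-T^\eps\quad\text{for all }0\le s\le t\le T.
\end{equation}
The implied constants depend only on the data, $\eps$, and the value of $w$ in \eqref{eq:crit}.
\end{Prop}

\begin{Prop}\label{P:trans}
If $X_n\to+\infty$ a.s., then \eqref{eq:crit} holds.
\end{Prop}

\begin{Prop}\label{P:speed}
There is $v_+\in[0,R]$ with the following properties.
\begin{itemize}
\item[(i)] For every $\eps>0$, $X_n\le(v_++\eps)n$ w.o.p.
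\item[(ii)] $v_+>0$ if and only if \eqref{eq:crit} holds. In that case, for every $\eps>0$, $X_n\ge(v_+-\eps)n$ w.o.p.
\item[(iii)] Among environments with the same data, $v_+$ is continuous with respect to convergence of finite-dimensional distributions.
\end{itemize}
\end{Prop}

\begin{proof}[Proof of Theorem~\ref{T:gen}]
Let $v_-$ be the number $v_+$ of the reflected environment. By Proposition~\ref{P:speed}(ii), at most one of $v_+$ and $v_-$ is positive. Then $v=v_+-v_-$ satisfies the stated deviation bound and is continuous. If $v=0$, the criterion fails in both directions. By Proposition~\ref{P:trans}, the first two alternatives of Lemma~\ref{L:01} are then excluded.
\end{proof}

\section{From transience to the finite-size criterion and beyond}\label{s:crit}

\subsection{Backtracks are subdiffusive}

\begin{Lem}
For all integers $k,K,T,w\ge1$ and $g\ge R$,
\begin{align}
\beta(2kg,T)&\le\beta(g,T)^k+Ck\,e^{-c_1g/\sqrt T},\label{eq:space}\\
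\beta(2w,KT)&\le K\beta(w,T)+K\kappa^{-2}\alpha(w).\label{eq:time}
\end{align}
\end{Lem}

\begin{proof}
A process that crosses $(0,2kg)$ to the left crosses the intervals $(2ig,(2i+1)g)$ one after the other, from $i=k-1$ down to $i=0$. Hence $\sB(0,2kg;0,T)\le\prod_i\sB(2ig,(2i+1)g;0,T)$. Applying (C.1) $k-1$ times gives \eqref{eq:space}.

For \eqref{eq:time}, let $Y$ be $(0,2w)$-admissible with $Y_0\ge2w$, and suppose that it reaches $(-\infty,0]$ by time $KT$. Its last visit to $[2w,\infty)$ before doing so falls in $[jT,(j+1)T)$ for some $j<K$. There are two cases. Either $Y$ goes from $[2w,\infty)$ to $(-\infty,w]$ within $[jT,(j+1)T]$, or it is in $(w,2w)$ at time $(j+1)T$ and from there leaves $(0,2w)$ on the left. For given $j$, the first event has probability at most $\sB(w,2w;jT,T)$. By Lemma~\ref{L:switch}, the second has probability at most
\[
\kappa^{-2}P_{w,(j+1)T}\big(X\text{ leaves $(0,2w)$ on the left}\big).
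\]
Neither bound depends on $Y$. Sum over $j$ and take expectations.
\end{proof}

\begin{Lem}\label{L:back}
If $\alpha(w)\to0$, then $\beta(w,w^2)\to0$.
\end{Lem}

\begin{proof}
Fix $\eps\in(0,1/2)$. Let $b(T)\le RT+1$ be the least $w$ with $\beta(w,T)\le\eps$, and let $u(T)=b(T)/\sqrt T$. Take $w=\max(b(T),\lceil\sqrt T/2\rceil)$ and $K=64k^4$. By \eqref{eq:space} with $g=kw$, and then \eqref{eq:time},
\[
\beta(4k^2w,KT)\le K\big(2^{-k}+Cke^{-c_1k/2}\big)+K\kappa^{-2}\alpha(2k^2w).
\]
Fix $k$ so large that the first term is at most $\eps/2$. For large $T$, so is the second. Thus $b(KT)\le4k^2w=\frac12\sqrt K\,w$. Since $b$ is non-decreasing, it follows that
\[
u(T')\le\tfrac23\max\big(u(\lceil T'/K\rceil),1\big)\quad\text{for all large }T'.
\]
Iterating gives $u(T')\le1$ for all large $T'$. In particular, $\beta(w,w^2)\le\eps$ for all large $w$.
\end{proof}

\subsection{One step of renormalisation}\label{ss:slices}
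Both propositions use the following count. Let $1\le\ell\le w$, let $K$ be a large integer, put $n=K^2$, and assume that
\begin{equation}\label{eq:small}
\phi(\ell,w)\le K^{-20}.
\end{equation}
For $0\le j<n$, \emph{slice} $j$ is the time interval $[jw^2,(j+1)w^2]$. Call it \emph{good} if $\sF(\ell,w)\le K^{-4}$ in each of the environments $\omega^{i\ell,jw^2}$, $|i|\le n$. By Markov's inequality, each of these bounds fails with probability at most $n^{-8}$. Let $G$ be the event that at most $\sqrt K$ slices are not good. By (C.2), for every $M$ and all $K$ large enough depending on $M$,
\begin{equation}\label{eq:G}
\P(G^c)\le K^{-M}.
\end{equation}

Now fix $\omega\in G$. Consider a process $Y$ together with levels $Z_j\in\ell\Z$ such that $Z_j\le Y_{jw^2}$ and $Z_j$ is known at time $jw^2$. Say that slice $j$ is \emph{tested} if $|Z_j|\le n\ell$ and $Y$ is $(Z_j-2w,Z_j+2w)$-admissible during that slice. A tested slice \emph{fails} if $Y$ reaches $(-\infty,Z_j-2w]$ during the slice or ends it below $Z_j+\ell$. A good slice fails with conditional probability at most $K^{-4}$, and there are $K^2$ slices. A union bound over sets of good slices gives
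\begin{equation}\label{eq:fail}
P\big(\text{more than }2\sqrt K\text{ slices fail}\big)\le K^{-2\sqrt K}\qquad\text{for }\omega\in G.
\end{equation}

\begin{Lem}\label{L:renorm}
For every $M$ there is $K_0(M)$ such that, for all $K\ge K_0(M)$ and $w\ge1$, the bound $\phi(w)\le K^{-20}$ implies $\phi(Kw)\le K^{-M}$.
\end{Lem}

\begin{proof}
Take $\ell=w$, $k=\lfloor K^{1/8}\rfloor$ and $\Lambda=2k^2w$. By \eqref{eq:sandwich}, $\beta(kw,w^2)\le1/2$. By \eqref{eq:space}, the variable
\[
\Sigma=\sum_{|i|\le n,\ 0\le j<n}\sB(iw-\Lambda,iw;jw^2,w^2)
\]
therefore has expectation at most $CK^4e^{-ck}$.

Let $\omega\in G$, and let $Y$ be $(-2Kw,2Kw)$-admissible with $Y_0\ge0$. Set
\[
Z_j=\min\big(w\lfloor Y_{jw^2}/w\rfloor,\ (2K-2)w\big),
\]
and let $J$ be the first $j$ with $Z_j<-Kw$, or $J=n$ if there is none. All slices $j<J$ are tested. Outside an event of probability at most $\Sigma+K^{-2\sqrt K}$, at most $2\sqrt K$ of them fail, and in none of them does $Y$ drop to $Z_j-\Lambda$ or below. A failure then lowers $Z$ by at most $\Lambda$. Every other slice raises $Z$ by at least $w$, unless $Z$ is at its cap. The total loss is at most $4K^{3/4}w$. For large $K$ it follows that $J=n$, that $Y$ stays above $-2Kw$, and that
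\[
Y_{nw^2}\ge(2K-2)w-4K^{3/4}w\ge Kw.
\]
Hence $\sF(Kw,Kw)\le\Sigma+K^{-2\sqrt K}$ on $G$. Take expectations and use \eqref{eq:G} with $M+1$ in place of $M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:apriori}]
Let $K_1=\max(K_0(40),2)$, and let $w_1$ be given by \eqref{eq:crit}. Put $w_{k+1}=K_kw_k$ and $K_{k+1}=K_k^2$. Lemma~\ref{L:renorm} gives $\phi(w_k)\le K_k^{-20}$ for all $k$, by induction. For any $M$, it then gives $\phi(w_{k+1})\le K_k^{-M}$ for all large $k$. Since $w_{k+1}=w_1K_k^2/K_1$, the sequence $\phi(w_k)$ decays faster than any power of $w_k$.

For large $T$ we can choose $w=w_k\in[T^{\eps/9},T^{\eps/3}]$. Take a union bound over the possible positions of the walk at the times $jw^2\le T$. Outside an event of probability $CT^2\phi(w)$, the walk advances by at least $w$ in each of these slices. Then $X_t-X_s\ge(t-s)/w-(2R+2)w^2$ for all $s\le t\le T$, which implies \eqref{eq:apriori}.
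\end{proof}

\subsection{Proof of Proposition~\ref{P:trans}}
Let $\gamma(\ell)=\P(\inf_tX_t\le-\ell)$. By transience $\alpha(\ell)\le\gamma(\ell)\to0$, so $\beta(w,w^2)\to0$ by Lemma~\ref{L:back}. Fix a large $K>K_1$. We claim that there is $\ell_0$, depending on $K$ and on the law of $\omega$, such that
\begin{equation}\label{eq:climb}
\text{if $\ell_0\le\ell\le w$ and \eqref{eq:small} holds, then }\ \phi\big(\min(2K\ell,Kw),\,Kw\big)\le K^{-20}.
\end{equation}

Apply Section~\ref{ss:slices} to the walk $X$, with $Z_j=\min(\ell\lfloor X_{jw^2}/\ell\rfloor,n\ell)$. By Lemma~\ref{L:switch} and a union bound, the following holds outside an event of annealed probability $3n^2\kappa^{-2}\gamma(\ell)$. For all $|i|\le n$ and $j<n$, if $X_{jw^2}\ge i\ell$ then the walk stays above $(i-1)\ell$ from that time on. In this case no slice lowers $Z$ by more than $\ell$, so all slices are tested. If at most $2\sqrt K$ of them fail, then $X_{nw^2}\ge(n-4\sqrt K)\ell\ge2K\ell$. By \eqref{eq:G} and \eqref{eq:fail},
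\[
\P(X_{K^2w^2}<2K\ell)\le K^{-30}+K^{-2\sqrt K}+3n^2\kappa^{-2}\gamma(\ell).
\]
Insert this in \eqref{eq:sandwich} at scale $Kw$. Having chosen $K$ large, and then $\ell_0$ large, we obtain \eqref{eq:climb}.

By transience, $\P(X_{w^2}<\ell_0)\to0$ as $w\to\infty$. So \eqref{eq:sandwich} shows that \eqref{eq:small} holds with $\ell=\ell_0$ and some $w\ge\ell_0$. Each application of \eqref{eq:climb} doubles the ratio $\ell/w$, until this ratio equals $1$. At that point $\phi(w)\le K^{-20}<K_1^{-20}$. \qed

\section{The speed}\label{s:speed}

\subsection{Fastest and slowest crossings}
For large $L$, let $g=g(L)=L^{4/5}$ and define
\begin{align*}
G^{\rm f}_\omega(t)&=\sup\Big\{P\big(\max_{s\le t}Y_s\ge L\big):\ Y\text{ is $(0,L)$-admissible},\ Y_0\le0\Big\},\\
G^{\rm s}_\omega(t)&=\min_{g\le x<L}P_{x,0}\big(X\text{ leaves $(0,L)$ on the right by time }t\big).
\end{align*}
These are distribution functions on $\{0,1,\dots,\infty\}$. Their values at $t$ are continuous functions of $\omega$ on $(0,L)\times[0,t)$. Let $T_L^{\rm f}$ and $T_L^{\rm s}$ be random variables with distribution functions $\E G^{\rm f}_\omega$ and $\E G^{\rm s}_\omega$. Then
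\begin{equation}\label{eq:compare}
\P(H_L\le t)\le\P(T_L^{\rm f}\le t),\qquad \P(T^{\rm s}_L\le t)\le\P(H_{L-g}\le t).
\end{equation}
With $\delta=1/100$ and $A\ge1$, set
\[
m^{\rm f}_L(A)=\frac{\E[T_L^{\rm f}\wedge AL]}L,\qquad m_L^{\rm s}=\frac{\E[T_L^{\rm s}\wedge L^{1+\delta}]}L .
\]

\begin{Lem}\label{L:additive}
Uniformly in $L'\in[L^{1.1},L^{1.3}]$, the following hold w.o.p.\ as $L\to\infty$.
\begin{itemize}
\item[(i)] $T^{\rm f}_{L'}\ge(m_L^{\rm f}(A)-C_AL^{-\delta})L'$.
\item[(ii)] If \eqref{eq:crit} holds, then $T^{\rm s}_{L'}\le(m_L^{\rm s}+CL^{-\delta})L'$.
\end{itemize}
The implied constants depend only on the data, on $A$ in (i), and on $w$ in (ii).
\end{Lem}

\begin{proof}
Let $x_i=i(L+g)$ and $k=\lfloor L'/(L+g)\rfloor$, so that $L^{0.1}/3\le k\le L^{0.3}$ and $kL=L'(1+O(L^{-0.1}))$. Consider the blocks $(x_i,x_i+L)$, $0\le i\le k+1$, up to time $L^{1.4}$. By (C.1), their environments can be coupled with independent copies, with agreement w.o.p. Let $\tau_0=0$, and for $i\ge1$ let $\tau_i$ be the first time the process under consideration reaches $[x_i-g,\infty)$.

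(i) Given $\omega$, define a Markov chain by $S_0=0$ and $S_{i+1}=S_i+W_i\wedge AL$, where $W_i$ has distribution function $G^{\rm f}_{\omega^{x_i,S_i}}$. Since admissible processes can wait, $P(S_{i+1}\le t\mid S_i=s)$ is non-increasing in $s$. Let $Y$ be $(0,L')$-admissible with $Y_0\le0$. It is at or to the left of $x_i$ at time $\tau_i$, so by induction $\tau_i$ stochastically dominates $S_i$ for $i\le k$. Hence $\P(T^{\rm f}_{L'}\le t)\le\P(S_k\le t)$.

The time $S_i$ uses only the blocks before the $i$-th one. If the blocks are independent, stationarity in time therefore makes the increments of $S$ i.i.d.\ under the annealed law, with mean $m_L^{\rm f}(A)L$. Hoeffding's inequality gives $S_k\ge k(m_L^{\rm f}(A)L-L^{1-\delta})$ w.o.p.

(ii) Let $u=L^{0.9}$. We construct stopping times $S_0=0$ and $S_{i+1}=S_i+u+W_i\wedge L^{1+\delta}$ for the walk, in an enlarged filtration. Given $\omega$ and the past up to time $S_i+u$, let $W_i$ have distribution function $G^{\rm s}_{\omega^{x_i,S_i+u}}$. If $X_{S_i+u}\ge x_i+g$, this law dominates that of $(\tau_{i+1}-S_i-u)_+$. In that case we realise $W_i$ as a function of the latter time and of an independent uniform variable, in such a way that $\tau_{i+1}\le S_i+u+W_i$. Otherwise we sample $W_i$ independently. Given $\omega$, the chain $S$ again uses only the blocks.

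We use \eqref{eq:apriori} with $T=L^2$ and $\eps=\delta/4$. With a union bound over starting points, it shows that $T_L^{\rm s}\le L^{1+\delta}$ w.o.p. Hence w.o.p.\ no $W_i$ is truncated. It also shows that w.o.p., for every $i$, $\tau_i\le S_i$ implies $X_{S_i+u}\ge x_i+g$. By induction, $H_{L'}\le\tau_{k+2}\le S_{k+2}$ w.o.p. As in (i), Hoeffding's inequality gives, w.o.p.,
\[
S_{k+2}\le(k+2)(u+m_L^{\rm s}L+L^{1-\delta})\le(m_L^{\rm s}+CL^{-\delta})L',
\]
where we used $m_L^{\rm s}\le L^\delta$. Finally, by \eqref{eq:apriori} the walk w.o.p.\ does not drop by $g(L')$ in this time. A union bound over the starting points in the definition of $G^{\rm s}$ completes the proof.
\end{proof}

Since $1.1^2<1.3$, any $L'\ge L^{1.1}$ can be reached from a large $L$ by steps of the kind allowed in Lemma~\ref{L:additive}. The errors add up to $O(L^{-\delta})$. Thus $m^{\rm f}_{L'}(A)\ge m_L^{\rm f}(A)-C_AL^{-\delta}$ for all such $L'$, and
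\begin{equation}\label{eq:sup}
m^{\rm f}(A):=\lim_Lm_L^{\rm f}(A)=\sup_{L\ge L_0(A)}\big(m_L^{\rm f}(A)-C_AL^{-\delta}\big)
\end{equation}
exists. By Lemma~\ref{L:additive}(i), $(T_L^{\rm f}/L)\wedge A$ is w.o.p.\ at least $m^{\rm f}(A)-\eps$, while its mean tends to $m^{\rm f}(A)$. So it converges to $m^{\rm f}(A)$ in probability. Put $\lambda_{\rm f}=\sup_Am^{\rm f}(A)\in[1/R,\infty]$. Then
\begin{equation}\label{eq:fast}
T_L^{\rm f}/L\to\lambda_{\rm f}\text{ in probability, and }T_L^{\rm f}\ge\lambda L\text{ w.o.p.\ for every }\lambda<\lambda_{\rm f}.
\end{equation}
We define $v_+=1/\lambda_{\rm f}$. In the same way, if \eqref{eq:crit} holds, then
\begin{equation}\label{eq:slow}
\lambda_{\rm s}:=\lim_Lm_L^{\rm s}=\inf_{L\ge L_0(w)}\big(m_L^{\rm s}+CL^{-\delta}\big)<\infty,\quad\text{and }T_L^{\rm s}\le\lambda L\text{ w.o.p.\ for every }\lambda>\lambda_{\rm s}.
\end{equation}

\subsection{The walk attains the fastest speed}

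\begin{Lem}\label{L:line}
If $v_+>0$, then for every $\eps>0$,
\[
\P\big(X_t\ge v_+t-\eps N\text{ for all }t\le N\big)\to1\qquad(N\to\infty).
\]
\end{Lem}

\begin{proof}
Write $v=v_+$ and fix $\zeta>0$, small compared with $\eps$ and $v$. Let $y(t)=vt-\eps N/2$ and $I=(a,b)$, where $a=\lfloor y(-2N)\rfloor$ and $b=\lfloor y(2N)\rfloor$. We use \eqref{eq:fast} twice.

First, with probability tending to one, $\omega$ admits an $I$-admissible process $Y$ with $Y_{-2N}\le a$ whose hitting time $\tau$ of $[b,\infty)$ is at most $(2+\zeta)N$ with probability $1-o(1)$.

Second, by \eqref{eq:compare}, w.o.p.\ $X_t\le vt+\zeta N$ for all $t\le5N$. Sum the quenched probability of the complementary event over all starting points in $I\times[-2N,3N]$. With probability tending to one, this sum is $o(1)$. Then, with probability $1-o(1)$, every stretch of $Y$ inside $I$ obeys the same bound. Splitting the path at its last visit to $(-\infty,a]$, we get
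\[
Y_t\le\max(Y_s,a+R)+v(t-s)+\zeta N\qquad\text{for }-2N\le s\le t\le\tau.
\]
Taking $s=-2N$ gives $Y_t\le y(t)+2\zeta N$ for $t\le\tau$. In particular $Y_0\le0$ and $\tau>N$. Taking $t=\tau$ gives $\max(Y_s,a+R)\ge y(s)-(v+2)\zeta N$. For $0\le s\le N$ the right-hand side exceeds $a+R$, so $Y_s\in I$ and $Y_s\ge vs-\eps N$.

Inside $I$, the process $Y$ moves as the quenched walk. Conditioning on $Y_0$, we find a site $x\le0$ such that
\[
P_{x,0}\big(X_t<vt-\eps N\text{ for some }t\le N\big)=o(1).
\]
By Lemma~\ref{L:switch}, the same holds with $x=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:speed}}
Part (i) follows from \eqref{eq:compare} and \eqref{eq:fast}.

Suppose that $v_+>0$. Lemma~\ref{L:line} gives $\alpha(w)\to0$ and $\P(X_{w^2}<w)\to0$. By Lemma~\ref{L:back} and \eqref{eq:sandwich}, $\phi(w)\to0$, so \eqref{eq:crit} holds.

Conversely, suppose that \eqref{eq:crit} holds. Then \eqref{eq:compare}, \eqref{eq:fast} and \eqref{eq:slow} give $\lambda_{\rm f}\le\lambda_{\rm s}<\infty$, so $v_+>0$. Let $\lambda>\lambda_{\rm f}$. By Lemma~\ref{L:switch},
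\[
\P(T_L^{\rm s}>\lambda L)\le\kappa^{-2}\Big(\P(H_L>\lambda L)+\P\big(\min_{t\le\lambda L}X_t\le-g\big)\Big).
\]
The right-hand side tends to zero, by Lemma~\ref{L:line} and \eqref{eq:apriori}. The variables $(T_L^{\rm s}/L)\wedge L^\delta$ are uniformly integrable by \eqref{eq:slow}, so $\lambda_{\rm s}\le\lambda$. Hence $\lambda_{\rm s}=\lambda_{\rm f}$. By \eqref{eq:compare} and \eqref{eq:slow}, the walk w.o.p.\ reaches $(v_+-\eps/2)n$ by time $n$. By \eqref{eq:apriori}, it w.o.p.\ does not drop by $\sqrt n$ before time $n$. This proves (ii).

For (iii), note that $m_L^{\rm f}(A)$, $m_L^{\rm s}$ and $\phi(w)$ are expectations of bounded continuous functions of finitely many coordinates of $\omega$. By \eqref{eq:sup}, $\lambda_{\rm f}$ is lower semicontinuous, so $v_+$ is upper semicontinuous. This gives continuity where $v_+=0$. At a law with $v_+>0$, the criterion \eqref{eq:crit} holds in a neighbourhood with a common $w$. On this neighbourhood $\lambda_{\rm s}$ is upper semicontinuous by \eqref{eq:slow}, so $v_+=1/\lambda_{\rm s}$ is lower semicontinuous. \qed

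\section{Lattice gases and entropy}\label{s:gas}

In this section, constants depend only on $|\cA|$, $r$, an upper bound on the rates, and lower bounds on $\pi$ and on the exchange rates.

We work in $[-N,N]$ and keep only the moves whose window lies in this interval. This gives a finite Markov chain that is reversible for $\mu$. The law of any finite family of variables $\eta_t(x)$ converges as $N\to\infty$. So it suffices to prove our estimates for such families and for large $N$, with constants independent of $N$.

Let $q_x(\eta,\eta')$ be the rates of the moves in the window $[x,x+r]$, and let
\[
\cE_x(f,f')=\tfrac12\sum_{\eta,\eta'}\mu(\eta)\,q_x(\eta,\eta')\,\big(f(\eta')-f(\eta)\big)\big(f'(\eta')-f'(\eta)\big).
\]
We write $\cE_x(f)=\cE_x(f,f)$ and $\cE=\sum_x\cE_x$. The restriction of $\eta$ to the sites $x\le n$ is $\eta_{\le n}$, and similarly for $\eta_{<n}$ and $\eta_{>n}$.

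\subsection{Information about a recorded history}
Fix $T\ge1$ and a finite set of \emph{recording times} in $[0,T]$. Let $h_t$ be the list of the configurations $(\eta_s)_{\le0}$ at the recording times $s\le t$. Define
\[
f(h,\eta)=\P(h_t=h\mid\eta_t=\eta),\qquad f^n=\mu(f\mid\eta_{\le n}).
\]
We suppress the dependence on $t$. For functions of $(h,\eta)$, the forms $\cE_x$ include a sum over $h$, and $\langle\cdot\rangle$ denotes the $\mu$-average summed over $h$. Thus $\langle f\rangle=1$. Put
\[
\cK_n=\langle f^n\log f^n\rangle,\quad j_n=\cK_n-\cK_{n-1},\quad\cD_x=\cE_x(f,\log f),\quad e_x=\cE_x(\sqrt f).
\]
Then $j_n$ is the mutual information between $h_t$ and $\eta_t(n)$ given $(\eta_t)_{<n}$, so $0\le j_n\le\log|\cA|$. For $n\ge1$, it vanishes at time $0$ and does not jump at recording times, because each new record is a function of $(\eta_t)_{<n}$. Also $e_x\le\min(\cD_x/4,C)$.

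Between recording times, each $f(h,\cdot)$ evolves under the semigroup of the gas, by reversibility. On each communicating class it is either positive or identically zero, and the latter classes are omitted from all sums involving logarithms. Hence
\begin{equation}\label{eq:dK}
\frac{d\cK_n}{dt}=-\sum_x\Gamma_{x,n},\qquad\Gamma_{x,n}=\cE_x(f,\log f^n).
\end{equation}

\begin{Lem}\label{L:flux}
Let $\bar\jmath_n=\cK_n-\cK_{n-r}$. Then $\Gamma_{x,n}=0$ for $x>n$, and $\Gamma_{x,n}\le\cD_x$ for $x\le n-r$. For $n-r<x\le n$,
\[
\Gamma_{x,n}\le\cD_x+C\sqrt{e_x\,\bar\jmath_n}.
\]
\end{Lem}

\begin{proof}
The first claim is clear. The functions $(a-b)\log(a/b)$ and $(\sqrt a-\sqrt b)^2$ are convex in $(a,b)$. So for $m\ge x+r$ we have $\cE_x(f^m,\log f^m)\le\cD_x$ and $\cE_x(\sqrt{f^m})\le e_x$. With $m=n$, this gives the second claim.

In the remaining case, $\Gamma_{x,n}=\cE_x(f^{x+r},\log f^n)$, and $f^{x+r}\le C_0f^n$ with $C_0=(\min\pi)^{-r}$. We use that, for $0<a\le C_0A$ and $0<b\le C_0B$,
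\begin{equation}\label{eq:elem}
(a-b)\log\frac AB\le(a-b)\log\frac ab+C\,|\sqrt a-\sqrt b|\,|\sqrt A-\sqrt B|.
\end{equation}
To see this, we may assume $a\ge b$ and $A>B$. Note that $a-b\le2\sqrt a\,(\sqrt a-\sqrt b)$. If $A\le2B$, use $a\le2C_0B$ and $\log(A/B)\le2(\sqrt A-\sqrt B)/\sqrt B$. If $A>2B$, use $\sqrt A\le4(\sqrt A-\sqrt B)$ and
\[
\log\frac AB-\log\frac ab\le\log\frac{C_0A}a\le2\sqrt{C_0A/a}.
\]
By \eqref{eq:elem} and Cauchy--Schwarz, $\Gamma_{x,n}\le\cD_x+C\sqrt{e_x\,\cE_x(\sqrt{f^n})}$. The moves in $[x,x+r]$ leave $f^{x-1}$ unchanged, and squared Hellinger distance is at most relative entropy. Therefore
\[
\cE_x(\sqrt{f^n})\le C\big\langle(\sqrt{f^n}-\sqrt{f^{x-1}})^2\big\rangle\le C(\cK_n-\cK_{x-1})\le C\bar\jmath_n.\qedhere
\]
\end{proof}

The next lemma is where the exchanges and stationarity enter.

\begin{Lem}\label{L:hardy}
For $n,m\ge1$ with $n+m+r\le N$,
\[
j_n\le Cm\sum_{x=n-r}^{n+m-1}e_x+\frac Cm .
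\]
\end{Lem}

\begin{proof}
Fix a letter $a$, and for $y\ge n$ let $p_y=\P(\eta_t(y)=a\mid h_t,(\eta_t)_{<n})$. Relative entropy is at most the $\chi^2$ distance, so $j_n\le C\max_a\E(p_n-\pi(a))^2$.

Let $\bar p$ be the average of $p_n,\dots,p_{n+m-1}$. Since $\eta_t$ has law $\mu$, Jensen's inequality gives $\E(\bar p-\pi(a))^2\le1/m$. Let $\sigma_y$ exchange the sites $y$ and $y+1$. It preserves $\mu$ and $\eta_{<n}$, so by Cauchy--Schwarz
\[
(p_y-p_{y+1})^2\le\Big(\frac{\mu(|f-f\circ\sigma_y|\mid\eta_{<n})}{f^{n-1}}\Big)^2\le\frac{4\,\mu\big((\sqrt f-\sqrt{f\circ\sigma_y})^2\mid\eta_{<n}\big)}{f^{n-1}} .
\]
The law of $(h_t,(\eta_t)_{<n})$ is $f^{n-1}\mu$. Hence $\E(p_y-p_{y+1})^2\le Ce_{y-i}$, where $i$ is the index in the definition of the gas. Conclude with $(p_n-\bar p)^2\le m\sum_{y=n}^{n+m-2}(p_y-p_{y+1})^2$.
\end{proof}

\begin{Prop}\label{P:weight}
Let $L=\lceil\sqrt T\rceil$ and $\psi(n)=(n_+/L)^3e^{n/L}$. Then
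\[
\sup_{t\le T}\sum_{n\ge1}\psi(n)j_n+\int_0^T\sum_x\psi(x)\cD_x\,dt\le C.
\]
\end{Prop}

\begin{proof}
Let $\Psi=\sum_{n=1}^N\psi(n)j_n$ and $\psi'(n)=\psi(n+1)-\psi(n)$. Summation by parts gives $\Psi=\sum_{n=0}^{N-1}\psi'(n)(\cK_N-\cK_n)$. By \eqref{eq:dK} and Lemma~\ref{L:flux},
\[
\frac{d\Psi}{dt}\le-\sum_x\psi(x)\cD_x+C\sum_{n\ge0}\psi'(n)\sum_{n-r<x\le n}\sqrt{e_x\bar\jmath_n}.
\]
The terms with $n<2r$ contribute at most $CL^{-3}$. For $n\ge2r$ we have $\psi'(n)\le C\psi(n)(n^{-1}+L^{-1})$, and $\psi$ varies by a bounded factor on $(n-r,n]$. Young's inequality then gives
\begin{equation}\label{eq:dPsi}
\frac{d\Psi}{dt}\le-\frac12\sum_x\psi(x)\cD_x+\frac{C(\Psi+1)}{L^2}+C\sum_{1\le n\le L}\frac{n}{L^3}\,j_n .
\end{equation}

Let $\zeta\in(0,1/(2r))$. In the last sum, use $j_n\le C$ for $n<1/\zeta$, and Lemma~\ref{L:hardy} with $m=\lceil\zeta n\rceil$ for $n\ge1/\zeta$. A given $e_x$ appears for at most $C\zeta x$ values of $n$, each of which is at most $2x$. Hence
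\[
\sum_{1\le n\le L}\frac n{L^3}\,j_n\le C\zeta^2\sum_x\psi(x)e_x+\frac{C}{\zeta^2L^2}.
\]
For a small enough constant $\zeta$, the first term is absorbed in \eqref{eq:dPsi}, and we get
\[
\frac{d\Psi}{dt}+\frac14\sum_x\psi(x)\cD_x\le\frac{C(\Psi+1)}{L^2}.
\]
Since $\Psi$ is continuous in time and $\Psi(0)=0$, Gr\"onwall's lemma concludes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{T:cone}}
We may assume that $D\ge CL$ for a large $C$. Let $h'_t$ record the sites $x\ge D$ at the same times as $h_t$. Denote by primes the reflected versions of the quantities above, where we condition on $\eta_{>n}$ in place of $\eta_{\le n}$. Let $F(h,h',\eta)=\P(h_t=h,h_t'=h'\mid\eta_t=\eta)$.

For $0\le n<D$, let $\mathcal I_n(t)$ be the mutual information between $(h_t,(\eta_t)_{\le n})$ and $(h'_t,(\eta_t)_{>n})$. It vanishes at time $0$ and does not jump at recording times. Since $\mu$ is a product measure,
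\[
\mathcal I_n=\langle F\log F\rangle-\cK_n-\cK_n',\qquad\frac{d\mathcal I_n}{dt}=\sum_x\big(\Gamma_{x,n}+\Gamma'_{x,n}-\cE_x(F,\log F)\big).
\]
The function $(a-b)\log(a/b)$ is convex and homogeneous, so $\cE_x(F,\log F)\ge\max(\cD_x,\cD'_x)$. By Lemma~\ref{L:flux}, only the windows that contain both $n$ and $n+1$ can contribute a positive term. Thus
\[
\mathcal I_n(T)\le C\int_0^T\sum_{n-r<x\le n}\Big(\cD_x+\cD_x'+\sqrt{\cD_x\bar\jmath_n}+\sqrt{\cD'_x\bar\jmath_n^{\,\prime}}\Big)dt .
\]
Average this over $n\in[D/3,2D/3]$. The weight $\psi$ and its reflection are at least $e^{D/(4L)}$ at all sites involved. By Proposition~\ref{P:weight} and Cauchy--Schwarz, the average is at most $CD^{-1}(1+\sqrt T)e^{-D/(4L)}$.

The mutual information between $h_T$ and $h_T'$ is at most $\mathcal I_n(T)$ for every $n$. Pinsker's inequality now gives the bound of the theorem, uniformly in $N$ and in the set of recording times. \qed

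\subsection{Rare events do not persist}
We first record a consequence of Proposition~\ref{P:weight}.

\begin{Lem}\label{L:local}
Let $B$ be determined by finitely many $\eta_t(x)$ with $x\in[a,b]$ and $t\in[0,T]$, and let $u(\eta)=\P(B\mid\eta_0=\eta)$. Then
\[
\big\|u-\mu(u\mid\eta|_{[a-D,b+D]})\big\|_{L^1(\mu)}\le Ce^{-cD/\sqrt T}.
\]
\end{Lem}

\begin{proof}
We may assume that $D\ge L$ and $b=0$. By Proposition~\ref{P:weight}, $\cK_N-\cK_D\le Ce^{-D/L}$ at time $T$. Pinsker's inequality gives $\langle|f-f^D|\rangle\le Ce^{-D/(2L)}$. After reversing time, $u$ is a sum of $f(h,\cdot)$ over a set of histories $h$. So $u$ is within $Ce^{-D/(2L)}$ of $\mu(u\mid\eta_{\le D})$ in $L^1(\mu)$. The same holds on the left. The two conditional expectations are commuting contractions of $L^1(\mu)$, which gives the claim.
\end{proof}

\begin{Prop}\label{P:C2}
The environments $\omega$ defined in the proof of Theorem~\ref{T:main} satisfy (C.2).
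\end{Prop}

\begin{proof}
If $\mathcal S=\{-1,1\}$, we first speed up the gas by a factor of two. In both cases $B_{i,j}$ is then determined by the gas at finitely many times in $[jw^2,(j+1)w^2)$, on an interval of at most $Cw$ sites. For large $N$, its probability is at most $2n^{-8}$. Put $B_j=\bigcup_iB_{i,j}$ and fix an integer $k$. We claim that, for $n$ large depending on $k$, every event $E$ determined by the gas up to time $j_0w^2$, with $\P(E)\ge n^{-k}$, satisfies
\begin{equation}\label{eq:claim}
\sum_{j_0\le j<n}\P(B_j\mid E)\le n^{1/5}.
\end{equation}

\emph{Step 1: choice of times.} For $t\ge j_0w^2$, let $g_t\le n^k$ be the density with respect to $\mu$ of the law of $\eta_t$ given $E$. Its entropy is initially at most $k\log n$, and it decreases at rate at least $4\cE(\sqrt{g_t})$. So we can choose times $t_j\in[(j-1)w^2,jw^2]$, for $j>j_0$, such that
\begin{equation}\label{eq:dissip}
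\sum_{j>j_0}\cE(\sqrt{g_{t_j}})\le kw^{-2}\log n .
\end{equation}

\emph{Step 2: localization.} Fix $j>j_0$. Write $g=g_{t_j}$ and $u_i=\P(B_{i,j}\mid\eta_{t_j}=\cdot\,)$. By Lemma~\ref{L:local}, $u_i$ is within $Ce^{-cn^{1/30}}$ in $L^1(\mu)$ of its conditional expectation $\tilde u_i$ given an interval $J_i$ of $m=\lfloor3n^{1/30}w\rfloor$ sites. Partition $\Z$ into blocks of $b=2\lceil n^{1/15}w\rceil$ sites, in two ways that differ by a shift of $b/2$. Each $J_i$ lies in a block of one of the two partitions. Split the indices $i$ into two groups accordingly, and for each group let $U=\min(1,\sum_i\tilde u_i)$. By the Markov property, $\P(B_j\mid E)$ is at most the sum of the two numbers $\mu(gU)$, plus $Cn^{k+1}e^{-cn^{1/30}}$.

\emph{Step 3: local equilibrium.} Fix one group. Let $\cG$ be generated by the letter counts in the blocks that contain its intervals, and by the configuration outside these blocks. Given $\cG$, the blocks are independent and uniformly arranged. The interchange process on $b$ consecutive sites has spectral gap at least $cb^{-2}$ \cite{CLR}. By tensorization,
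\[
\mu\big((\sqrt g-\mu(\sqrt g\mid\cG))^2\big)\le Cb^2\cE(\sqrt g).
\]
Let $\bar g=\mu(g\mid\cG)$. Since $g\le2\bar g+2(\sqrt g-\mu(\sqrt g\mid\cG))^2$ and $0\le U\le1$,
\begin{equation}\label{eq:gU}
\mu(gU)\le Cb^2\cE(\sqrt g)+2\sum_i\mu\big(\bar g\,\mu(\tilde u_i\mid\cG)\big).
\end{equation}

Let $\hat\pi$ be the empirical law of the letters in the block that contains $J_i$. By Hoeffding's inequality, $\|\hat\pi-\pi\|_\infty\le m^{-1/2}$ outside an event of $\mu$-probability $Ce^{-2b/m}$. Assume that this bound holds. Given $\cG$, the block has the law $\hat\pi^{\otimes b}$ conditioned on its letter counts. By Stirling's formula, this conditioning event has probability at least $cb^{-(|\cA|-1)/2}$. Given the letters on $J_i$, its probability is at most $Cb^{-(|\cA|-1)/2}$, because $m\le b/2$. So the conditional law on $J_i$ is at most $C\hat\pi^{\otimes m}$. By Cauchy--Schwarz,
\[
\mu(\tilde u_i\mid\cG)\le C\mu(\tilde u_i)^{1/2}\Big(1+\sum_{a\in\cA}\frac{(\hat\pi(a)-\pi(a))^2}{\pi(a)}\Big)^{m/2}\le Cn^{-4}.
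\]
Each term of the sum in \eqref{eq:gU} is therefore at most $Cn^{-4}+Cn^ke^{-cn^{1/30}}$. Now sum over $j$, bounding the term $j=j_0$ by one, and use \eqref{eq:dissip}. The left-hand side of \eqref{eq:claim} is at most $2+Ckn^{2/15}\log n$ for large $n$, which proves the claim.

\emph{Step 4: moments.} Let $V$ be the number of $j$ for which $B_j$ occurs, and let
\[
a_l=\E\binom Vl=\sum_{j_1<\dots<j_l}\P(B_{j_1}\cap\dots\cap B_{j_l}).
\]
Apply \eqref{eq:claim} to $E=B_{j_1}\cap\dots\cap B_{j_{l-1}}$ whenever $\P(E)\ge n^{-k}$. For $l\le k$, the remaining terms contribute at most one. Hence $a_l\le n^{1/5}a_{l-1}+1$, and $a_k\le(k+1)n^{k/5}$. By Markov's inequality, $\P(V>n^{1/4})\le C_kn^{-k/20}$. As $k$ is arbitrary, (C.2) follows.
\end{proof}

\end{document}
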